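\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Invariant subspaces of Bishop operators]{Complexified determinants and invariant subspaces of Bishop operators for all irrational frequencies}
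\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bishop operator $f(x)\mapsto x f(\{x+\alpha\})$ has a non-trivial closed hyperinvariant subspace in $L^p[0,1)$, $1\le p<\infty$, for every irrational $\alpha$. Earlier results needed an arithmetic condition which fails on a residual set of frequencies. The conclusion holds for all weighted shifts over an ergodic transformation whose matrix weight is bounded and has log-integrable determinant. The proof complexifies a phase, as in the global theory of quasi-periodic cocycles. Asymptotics and convexity force the complexified determinant to bend, and we show that such a bend produces spectral subspaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be irrational and $1\le p<\infty$. The \emph{Bishop operator} on $L^p[0,1)$ is
\begin{equation}\label{eq_bishop}
(T_\alpha f)(x):=x\,f(\{x+\alpha\}),
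\end{equation}
where $\{\cdot\}$ is the fractional part. E.~Bishop proposed these operators in the 1950s as possible counterexamples to the invariant subspace problem (see \cite{Da,CGMU}). The spectrum of $T_\alpha$ is the closed disc of radius $\mathrm{e}^{-1}$ and contains no eigenvalues \cite{Pa}, so neither eigenvectors nor Riesz projections are available.

Recall that a closed subspace is \emph{hyperinvariant} for $T$ if it is invariant under every bounded operator commuting with $T$. It is \emph{non-trivial} if it is neither zero nor the whole space.

Davie \cite{Da} found non-trivial hyperinvariant subspaces for $T_\alpha$ when $\alpha$ is not a Liouville number. MacDonald \cite{Mac} extended this to weights analytic near $[0,1]$, and Flattot \cite{Fl} reached some Liouville frequencies. To our knowledge the strongest result is that of Chamizo, Gallardo-Guti\'errez, Monsalve-L\'opez and Ubis \cite{CGMU}. It assumes that the continued fraction denominators of $\alpha$ satisfy
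\begin{equation}\label{eq_arith}
\log q_{j+1}=O\big(q_j/(\log q_j)^3\big).
\end{equation}

These works use functional calculi going back to Wermer \cite{We} and Atzmon \cite{At}, which need orbits of non-quasianalytic growth. It is shown in \cite{CGMU} that the required growth condition actually fails once $\alpha$ is slightly more Liouvillean than \eqref{eq_arith} allows. The frequencies left open form a residual set.

Our main result answers Bishop's question for all frequencies.

\begin{theorem}\label{thm_main}
For every irrational $\alpha$ and every $1\le p<\infty$, the operator $T_\alpha$ has a non-trivial closed hyperinvariant subspace in $L^p[0,1)$.
\end{theorem}

The proof uses neither the arithmetic of $\alpha$ nor the regularity of the weight. Throughout, $\tau$ is an invertible, ergodic, measure preserving transformation of a non-atomic standard probability space $(\Omega,\mu)$. For $A\in L^\infty(\Omega,M_d(\CC))$ define, on $L^p(\Omega,\CC^d)$,
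\begin{equation}\label{eq_T}
(Tf)(x):=A(x)f(\tau x),\qquad I(A):=\frac1d\int_\Omega\log\abs{\det A}\ud\mu .
\end{equation}
The cocycle $(\tau,A)$ may be singular, in the sense that $\det A$ need not be bounded away from zero.

\begin{theorem}\label{thm_general}
If $I(A)>-\infty$, then $T$ has a non-trivial closed hyperinvariant subspace in $L^p(\Omega,\CC^d)$ for every $1\le p<\infty$.
\end{theorem}

Theorem \ref{thm_main} is the case $d=1$, $A(x)=x$, for which $I(A)=-1$. Every weight which is analytic near $[0,1]$ and not identically zero is covered as well.

The subspaces are explicit. For $\lambda\in\CC$ and $r>0$ put
\begin{equation}\label{eq_E}
\cE(\lambda,r):=\Big\{f:\ \limsup_{k\to\infty}\norm{(T-\lambda)^kf}^{1/k}\le r\Big\},\qquad \cV(\lambda,r):=\overline{\cE(\lambda,r)}.
\end{equation}
Clearly $\cV(\lambda,r)$ is a hyperinvariant subspace. The difficulty is to show that it is neither too small nor too large. For scalar weights we obtain a precise picture.

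\begin{theorem}\label{thm_structure}
Let $d=1$, $I(A)>-\infty$ and $1\le p<\infty$. Set $\Gamma:=\{\abs{\lambda}=\mathrm{e}^{I(A)}\}$.
\begin{itemize}
\item[(i)] $\cV(\lambda,r)\ne\{0\}$ if $\dist(\lambda,\Gamma)<r$, and $\cV(\lambda,r)=\{0\}$ if $\dist(\lambda,\Gamma)>r$.
\item[(ii)] $\cV(\lambda,r)\cap\cV(\lambda',r')=\{0\}$ if $\abs{\lambda-\lambda'}>r+r'$.
\item[(iii)] For every $r>0$, finitely many of the spaces $\cV(\zeta,r)$, $\zeta\in\Gamma$, span a dense subspace.
\end{itemize}
\end{theorem}

One step of our proof, the lower bound \eqref{eq_lower}, follows the pattern of the computation by Jitomirskaya and Marx \cite{JM} of the Lyapunov exponent of extended Harper's model, which builds on Avila's global theory \cite{Av} and on Herman's use of subharmonicity \cite{He}. They move the phase into the complex plane, evaluate the exponent at infinity where the cocycle becomes trivial, and come back by convexity. This is insensitive both to zeros of the determinant and to the arithmetic of the frequency, which are the two obstacles in \eqref{eq_bishop}.

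The weight in \eqref{eq_bishop} is not analytic on the circle, so $x$ cannot be complexified. We insert a phase in front of the shift and complexify that instead. The Fuglede--Kadison determinant takes the place of the Lyapunov exponent. Its two asymptotes have different slopes, so it cannot be affine. In \cite{Av,JM}, such non-regularity is a consequence of being in the spectrum. We need an implication in the other direction: non-regularity produces vectors localized in the spectrum.

That implication is closely related to the theorem of Haagerup and Schultz \cite{HS} on invariant projections in II$_1$ factors. We give a short direct argument, based on the Riccati recursion of linear prediction theory. It supplies the operator norm bounds needed for hyperinvariance, for $p\neq2$, and for Theorem \ref{thm_structure}. The scalar determinant formula in Proposition \ref{prop_exact} is known \cite{DS,De}; we include a proof.

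The paper is organized as follows. Sec.~\ref{sec_complex} introduces complexified determinants and shows that non-regularity yields spectral subspaces in a von Neumann algebra. Sec.~\ref{sec_asympt} computes the asymptotics, and Sec.~\ref{sec_extra} extrapolates to real phases. In Sec.~\ref{sec_Lp} we pass to $L^p$ and prove the theorems above. Sec.~\ref{sec_alt} derives the bare existence of invariant subspaces in $L^2$ from \cite{HS}, and Sec.~\ref{sec_concl} treats general difference operators. Two elementary lemmas are proved in the Appendix.

\section{Complexified determinants}\label{sec_complex}

\subsection{Difference operators -- General results}

Write $\TT=\mathbb{R}/\mathbb{Z}$ and $e(t)=\mathrm{e}^{2\pi it}$. Let $\cA$ be the algebra of series
\[
a=\sum_{n\in\mathbb{Z}}a_nU^n,\qquad a_n\in L^\infty(\Omega,M_d(\CC)),\qquad \norm{a}_1:=\sum_n\norm{a_n}_\infty<\infty,
\]
with the rule $Ua_nU^{-1}=a_n\circ\tau$. It acts on every $L^p(\Omega,\CC^d)$ by
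\[
(\pi(a)f)(x):=\sum_n a_n(x)f(\tau^nx),\qquad \norm{\pi(a)}\le\norm{a}_1 .
\]
We also write $T$ for the element $AU\in\cA$, whose image under $\pi$ is the operator \eqref{eq_T}.

We now insert the phase. On $\mathcal{H}=L^2(\Omega,\CC^d)$ put
\[
a(t):=\sum_ne(nt)\,\pi(a_nU^n),\qquad t\in\TT .
\]
The family $(a(t))_{t}$ acts fiberwise on $L^2(\TT,\mathcal{H})$. The von Neumann algebra $\cM$ generated by these operators is the crossed product $L^\infty(\Omega,M_d(\CC))\rtimes_\tau\mathbb{Z}$. We use the following standard facts (see \cite[Ch.~IV.7 and V.7]{Ta}).

\begin{itemize}
\item[(M1)] $\cM$ is a factor. Each $a\in\cM$ acts by a measurable family $(a(t))_t$, and $\norm{a}=\operatorname{ess\,sup}_t\norm{a(t)}$.
\item[(M2)] The translations $\gamma_s(a)(t):=a(t+s)$ are automorphisms of $\cM$. Each $a\in\cM$ is determined by its Fourier coefficients $a_n\in L^\infty(\Omega,M_d(\CC))$, given by the weak integrals
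\[
a_nU^n=\int_\TT e(-ns)\gamma_s(a)\ud s .
\]
They satisfy $\norm{a_n}_\infty\le\norm{a}$, and $\cA$ consists of those $a$ for which they are summable.
\item[(M3)] $\tr a:=\frac1d\int\operatorname{Tr}a_0\ud\mu$ is a faithful, normal, $\gamma$-invariant tracial state.
\end{itemize}

The Fuglede--Kadison determinant of $a\in\cM$ is $\Delta(a):=\exp\tr\log\abs{a}\in[0,\infty)$. It is $\gamma$-invariant, and $\log\Delta(AU^n)=I(A)$. We recall its basic properties \cite{FK,Br}.

\begin{itemize}
\item[(D1)] $\Delta(ab)=\Delta(a)\Delta(b)$, $\Delta(a^*)=\Delta(a)$, and $\Delta(1+a^*a)=\Delta(1+aa^*)$.
\item[(D2)] On positive elements, $\log\Delta$ is monotone and concave. If $p_n\downarrow p\ge0$ strongly, then $\Delta(p_n)\downarrow\Delta(p)$.
\item[(D3)] If $z\mapsto a_z\in\cM$ is holomorphic on a domain, then $\log\Delta(a_z)$ is subharmonic or identically $-\infty$.
\end{itemize}

Given a difference operator $D=\sum_{k=m}^nA_kU^k$, we complexify the phase by setting
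\begin{equation}\label{eq_L}
D_z:=\sum_{k=m}^n z^kA_kU^k,\qquad L(D;\epsilon):=\log\Delta(D_{\mathrm{e}^{\epsilon}}),\qquad z\in\CC\setminus\{0\},\ \epsilon\in\mathbb{R}.
\end{equation}

\begin{prop}\label{prop_convex}
$L(D;\cdot)$ is convex or identically $-\infty$.
\end{prop}

\begin{proof}
Since $\gamma_t(D_z)=D_{e(t)z}$, the function $\log\Delta(D_z)$ depends only on $\abs{z}$. By (D3) it is subharmonic, hence convex in $\log\abs{z}$.
\end{proof}

\subsection{Non-regularity produces spectral subspaces}

For $S\in\cM$ let
\[
u_S(\lambda):=\log\Delta(S-\lambda).
\]
This function is subharmonic and equals $\log\abs{\lambda}+o(1)$ at infinity. Its Riesz measure $\nu_S$, the Brown measure of $S$, is therefore a compactly supported probability measure.

\begin{definition}
A point $\lambda\in\CC$ is \emph{regular} for $S$ if $u_S$ is harmonic near $\lambda$, that is, if $\lambda\notin\operatorname{supp}\nu_S$.
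\end{definition}

For $T=AU$ we have $\gamma_t(T)=e(t)T$. Hence $u_T$ is radial, and
\[
L(T-\lambda;\epsilon)=\epsilon+u_T(\mathrm{e}^{-\epsilon}\lambda).
\]
So $\lambda\ne0$ is regular for $T$ exactly when $L(T-\lambda;\cdot)$ is affine near $\epsilon=0$. This matches the notion of regularity in \cite{Av,JM}.

\begin{theorem}\label{thm_corner}
Let $S\in\cM$, let $\lambda$ be non-regular for $S$, and let $r>0$. Then there are non-zero positive elements $a,b\in\cM$ such that
\begin{equation}\label{eq_ab}
\norm{(S-\lambda)^ka}\le r^k,\qquad \norm{b(S-\lambda)^k}\le r^k\qquad\text{for all }k\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
Since $u_{S^*}(\overline\lambda)=u_S(\lambda)$, the element $b$ is obtained by constructing $a$ for $S^*$ and $\overline\lambda$. We construct $a$.

Put $B:=(S-\lambda)/r$. Every disc centered at $\lambda$ has positive $\nu_S$-measure. By Jensen's formula, $u_S(\lambda)$ is then strictly smaller than the mean of $u_S$ over the circle of radius $r$ about $\lambda$, and this mean is finite. In terms of $B$,
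\begin{equation}\label{eq_defect}
\log\Delta(B)<\kappa:=\int_\TT\log\Delta(1-e(t)B)\ud t .
\end{equation}

For $n\ge1$ define
\[
Y_n:=\sum_{k=0}^{n-1}(B^*)^kB^k\ge1,\qquad Q_n:=Y_n^{-1}.
\]
The $Y_n$ increase, so the $Q_n$ decrease strongly to some $Q\in\cM$, $Q\ge0$. We show that $Q\ne0$ by estimating the growth of $\Delta(Y_n)$ in two ways.

\emph{Step 1.} We have $Y_{n+1}=1+B^*Y_nB$. By (D1),
\[
\Delta(Y_{n+1})=\Delta\big(1+Y_n^{1/2}BB^*Y_n^{1/2}\big)=\Delta(Y_n)\,\Delta(Q_n+BB^*).
\]
By (D2), the last factor decreases to $\Delta(Q+BB^*)$. Therefore
\begin{equation}\label{eq_growth1}
\lim_{n\to\infty}\frac1n\log\Delta(Y_n)=\log\Delta(Q+BB^*).
\end{equation}

\emph{Step 2.} Let
\[
G_n(t):=\sum_{k=0}^{n-1}e(kt)B^k=\prod_{j=1}^{n-1}\big(1-e(t+j/n)B\big).
\]
Then $Y_n=\int_\TT G_n(t)^*G_n(t)\ud t$. Concavity and multiplicativity give
\begin{equation}\label{eq_growth2}
\log\Delta(Y_n)\ge2\int_\TT\log\Delta(G_n(t))\ud t=2(n-1)\kappa .
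\end{equation}

Combining \eqref{eq_defect}, \eqref{eq_growth1} and \eqref{eq_growth2}, we find
\[
\log\Delta(Q+BB^*)\ge2\kappa>\log\Delta(BB^*).
\]
Hence $Q\neq0$.

\emph{Step 3.} Put $a:=Q^{1/2}$. From $Q\le Y_n^{-1}$ we get
\[
\norm{Y_n^{1/2}a}^2=\norm{Y_n^{1/2}QY_n^{1/2}}\le1 .
\]
For $k<n$ we have $(B^*)^kB^k\le Y_n$, so $\norm{B^ka}\le1$. As $n$ is arbitrary, this proves \eqref{eq_ab}.
\end{proof}

\section{Asymptotic analysis}\label{sec_asympt}

To apply Theorem \ref{thm_corner} we need two distinct non-regular points. We look for them by letting $\epsilon\to\pm\infty$, where only one term of $D_z$ survives.

\begin{prop}\label{prop_asy}
For $D=\sum_{k=m}^nA_kU^k$,
\[
\lim_{\epsilon\to+\infty}\big(L(D;\epsilon)-n\epsilon\big)=I(A_n),\qquad
\lim_{\epsilon\to-\infty}\big(L(D;\epsilon)-m\epsilon\big)=I(A_m).
\]
\end{prop}

\begin{proof}
Consider, for $\zeta\in\CC$,
\[
v(\zeta):=\log\Delta\Big(\sum_{k=m}^n\zeta^{n-k}A_kU^k\Big).
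\]
Then $v(0)=I(A_n)$, and $v(\zeta)=L(D;\epsilon)-n\epsilon$ whenever $\abs{\zeta}=\mathrm{e}^{-\epsilon}$. By (D3), $v$ is subharmonic or identically $-\infty$. As $v$ is radial, the sub-mean value property gives $v\ge v(0)$. Upper semicontinuity gives $\limsup_{\zeta\to0}v(\zeta)\le v(0)$. This proves the first limit. For the second, use $\sum_k\zeta^{k-m}A_kU^k$.
\end{proof}

\section{Extrapolation}\label{sec_extra}

A convex function lies above its asymptotes. Propositions \ref{prop_convex} and \ref{prop_asy} thus give
\begin{equation}\label{eq_lower}
L(D;\epsilon)\ge\max\{m\epsilon+I(A_m),\ n\epsilon+I(A_n)\}\qquad\text{for all }\epsilon\in\mathbb{R}.
\end{equation}
In particular this holds at $\epsilon=0$, whether or not $D$ is invertible.

\begin{coro}\label{coro_two}
Let $D=\sum_{k=m}^nA_kU^k$ with $n\ge1$ and $I(A_n)>-\infty$. Then $D$ has at least two non-regular points.
\end{coro}

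\begin{proof}
The top coefficient of $D-\lambda$ is $A_n$ for every $\lambda$. By \eqref{eq_lower}, $u_D\ge I(A_n)$ on all of $\CC$. At an atom of $\nu_D$ we would have $u_D=-\infty$. So $\nu_D$ is a probability measure without atoms, and its support is infinite.
\end{proof}

This is enough for Theorem \ref{thm_general}. For scalar shifts, \eqref{eq_lower} is an equality. The slope of $L$, which is the analogue of Avila's acceleration, then takes only the values $0$ and $1$.

\begin{prop}\label{prop_exact}
Let $d=1$, $T=AU$ and $I(A)>-\infty$. Then
\begin{equation}\label{eq_exact}
L(T-\lambda;\epsilon)=\max\{\log\abs{\lambda},\ \epsilon+I(A)\}.
\end{equation}
In particular, the set of non-regular points of $T$ is the circle $\Gamma$.
\end{prop}

\begin{proof}
Replacing $A$ by $\mathrm{e}^\epsilon A$, we may take $\epsilon=0$. The case $\lambda=0$ is clear, and the lower bound is \eqref{eq_lower}.

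For the upper bound, write $T^n=A^{(n)}U^n$, where $A^{(n)}:=\prod_{j=0}^{n-1}A\circ\tau^j$. Since $u_T$ is radial, factoring $T^n-\lambda^n$ shows that
\[
n\,u_T(\lambda)=\log\Delta(T^n-e(t)\lambda^n)\qquad\text{for every }t .
\]
The average over $t$ of $(T^n-e(t)\lambda^n)(T^n-e(t)\lambda^n)^*$ is $\abs{A^{(n)}}^2+\abs{\lambda}^{2n}$. By concavity,
\begin{align*}
u_T(\lambda)&\le\frac1{2n}\int_\Omega\log\big(\abs{A^{(n)}}^2+\abs{\lambda}^{2n}\big)\ud\mu\\
&\le\frac{\log2}{2n}+\int_\Omega\max\Big\{\frac1n\log\abs{A^{(n)}},\ \log\abs{\lambda}\Big\}\ud\mu .
\end{align*}
By the ergodic theorem, $\frac1n\log\abs{A^{(n)}}\to I(A)$ in $L^1$. Letting $n\to\infty$ gives the claim.
\end{proof}

\section{Invariant subspaces in $L^p$}\label{sec_Lp}

Elements of $\cM$ do not in general act on $L^p(\Omega,\CC^d)$, whereas elements of $\cA$ do. We pass from $\cM$ to $\cA$ by averaging over a short interval of phases. Because a change of phase only rotates $T$, this enlarges the disc in \eqref{eq_ab} only slightly.

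For $a\in\cM$ and $\varphi\in C^\infty(\TT)$, define the weak integral
\[
a_\varphi:=\int_\TT\varphi(t)\gamma_t(a)\ud t .
\]
Its zeroth Fourier coefficient is $a_0\int\varphi$.

\begin{lemma}\label{lem_smooth}
Let $T=AU$, and let $a,b$ satisfy \eqref{eq_ab} with $S=T$. Suppose $\varphi$ is supported in $[t_0-\eta,t_0+\eta]$, and put
\[
\zeta:=e(-t_0)\lambda,\qquad s:=r+2\pi\eta\abs{\lambda}.
\]
Then $a_\varphi,b_\varphi\in\cA$, and there is $C$ such that for all $k\ge0$
\begin{equation}\label{eq_l1}
\norm{(T-\zeta)^ka_\varphi}_1+\norm{b_\varphi(T-\zeta)^k}_1\le C(1+k)^2s^k .
\end{equation}
\end{lemma}

\begin{proof}
We treat $a$. For $b$, reverse the order of the factors.

Applying $\gamma_t$ to \eqref{eq_ab} gives $\norm{(T-e(-t)\lambda)^k\gamma_t(a)}\le r^k$. For $t\in\operatorname{supp}\varphi$ we have $\abs{e(-t)\lambda-\zeta}\le2\pi\eta\abs{\lambda}$. The binomial theorem then yields $\norm{(T-\zeta)^k\gamma_t(a)}\le s^k$. Integrating,
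\begin{equation}\label{eq_psi}
\norm{(T-\zeta)^ka_\psi}\le\norm{\psi}_{L^1}\,s^k\qquad\text{for }\psi\in\{\varphi,\varphi',\varphi''\}.
\end{equation}

Fix $k$ and let $c:=(T-\zeta)^ka_\varphi$. The map
\[
t\mapsto\gamma_t(c)=(e(t)T-\zeta)^k\,a_{\varphi(\cdot-t)}
\]
is smooth in norm. Its second derivative at $t=0$ is
\begin{align*}
c''={}&-4\pi^2\big[kT(T-\zeta)^{k-1}+k(k-1)T^2(T-\zeta)^{k-2}\big]a_\varphi\\
&-4\pi i\,kT(T-\zeta)^{k-1}a_{\varphi'}+(T-\zeta)^ka_{\varphi''},
\end{align*}
where terms with a vanishing numerical coefficient are omitted. By \eqref{eq_psi}, $\norm{c''}\le C_1(1+k)^2s^k$ with $C_1$ independent of $k$. The $n$th Fourier coefficient of $c''$ is $-4\pi^2n^2c_n$. Hence, by (M2),
\[
\norm{c}_1\le\norm{c}+\sum_{n\neq0}\frac{\norm{c''}}{4\pi^2n^2}=\norm{c}+\frac{\norm{c''}}{12}.
\]
This proves \eqref{eq_l1}. The case $k=0$ shows that $a_\varphi\in\cA$.
\end{proof}

The next two lemmas are proved in Appendix \ref{app}.

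\begin{lemma}\label{lem_faithful}
If $c\in\cA$ and $c_0\ne0$, then $\pi(c)\neq0$ on $L^p(\Omega,\CC^d)$.
\end{lemma}

\begin{lemma}\label{lem_sep}
Let $T$ and $R$ be bounded operators on a Banach space, and define $\cV(\lambda,r)$ by \eqref{eq_E}. Suppose that
\[
\limsup_{k\to\infty}\norm{R(T-\zeta)^k}^{1/k}\le s\qquad\text{and}\qquad\abs{\lambda-\zeta}>r+s .
\]
Then $R$ vanishes on $\cV(\lambda,r)$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm_general} and \ref{thm_main}]
By Corollary \ref{coro_two}, $T$ has two non-regular points $\lambda\ne\lambda'$. Let $s:=\abs{\lambda-\lambda'}/3$. Theorem \ref{thm_corner}, applied at $\lambda$ and at $\lambda'$, gives non-zero $a,b\ge0$ with
\[
\norm{(T-\lambda)^ka}\le(s/2)^k,\qquad\norm{b(T-\lambda')^k}\le(s/2)^k .
\]
The trace is faithful, so $a_0\ne0$ and $b_0\neq0$.

Choose $\eta>0$ with $2\pi\eta\max\{\abs{\lambda},\abs{\lambda'}\}\le s/2$. Choose $\varphi$ supported in $[-\eta,\eta]$ with $\int\varphi=1$. By Lemmas \ref{lem_smooth} and \ref{lem_faithful}, $\pi(a_\varphi)$ and $\pi(b_\varphi)$ are non-zero bounded operators on $L^p$.

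By \eqref{eq_l1}, the range of $\pi(a_\varphi)$ lies in $\cE(\lambda,s)$. By \eqref{eq_l1} and Lemma \ref{lem_sep}, $\pi(b_\varphi)$ vanishes on $\cV(\lambda,s)$. Thus
\[
\{0\}\ne\operatorname{Ran}\pi(a_\varphi)\subseteq\cV(\lambda,s)\subseteq\operatorname{Ker}\pi(b_\varphi)\ne L^p ,
\]
and the hyperinvariant subspace $\cV(\lambda,s)$ is non-trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_structure}]
By Proposition \ref{prop_exact}, every $\zeta\in\Gamma$ is non-regular. The construction just given shows that $\cE(\zeta,s)\neq\{0\}$ for all $s>0$. The binomial theorem gives $\cE(\zeta,s)\subseteq\cE(\lambda,s+\abs{\lambda-\zeta})$. This proves the first half of (i).

For the rest, fix $s>0$ and $\lambda_0\in\Gamma$. Take $a,b$ from Theorem \ref{thm_corner}, at the point $\lambda_0$ and with radius $s/2$. Choose $\eta>0$ with $2\pi\eta\abs{\lambda_0}\le s/2$. Let $\varphi_1,\dots,\varphi_J$ be a smooth partition of unity on $\TT$, with $\varphi_j$ supported in $[t_j-\eta,t_j+\eta]$. Put $\zeta_j:=e(-t_j)\lambda_0\in\Gamma$. Then
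\begin{equation}\label{eq_partition}
\sum_ja_{\varphi_j}=a_0,\qquad\sum_jb_{\varphi_j}=b_0 .
\end{equation}
Lemmas \ref{lem_smooth} and \ref{lem_sep} give
\begin{gather}
\operatorname{Ran}\pi(a_{\varphi_j})\subseteq\cV(\zeta_j,s),\label{eq_ran}\\
\pi(b_{\varphi_j})\,\cV(\lambda,r)=\{0\}\quad\text{whenever }\abs{\lambda-\zeta_j}>r+s .\label{eq_ker}
\end{gather}
The sets $E:=\{a_0\neq0\}$ and $F:=\{b_0\ne0\}$ have positive measure. Note also that $A\ne0$ a.e., since $I(A)>-\infty$.

Let $W$ be the closed span of the $\cV(\zeta_j,s)$. By \eqref{eq_partition} and \eqref{eq_ran}, $W$ contains $a_0L^p$, hence its closure $L^p(E)$. As $W$ is $T$-invariant and $A\neq0$ a.e., it contains $L^p(\tau^{-k}E)$ for all $k\ge0$. By ergodicity these sets cover $\Omega$ up to a null set. So $W=L^p$, which proves (iii).

Next, we claim that a $T$-invariant subspace $V$ annihilated by all the $\pi(b_{\varphi_j})$ is zero. Indeed, for $f\in V$, \eqref{eq_partition} gives $b_0\,T^kf=0$ for all $k\ge0$. So $f$ vanishes on $\bigcup_{k\ge0}\tau^kF$, which has full measure.

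If $\dist(\lambda,\Gamma)>r$, take $s<\dist(\lambda,\Gamma)-r$. By \eqref{eq_ker}, the claim applies to $V=\cV(\lambda,r)$. This completes (i).

For (ii), take $2s<\abs{\lambda-\lambda'}-r-r'$. For each $j$, either $\abs{\lambda-\zeta_j}>r+s$ or $\abs{\lambda'-\zeta_j}>r'+s$. Hence the claim applies to $V=\cV(\lambda,r)\cap\cV(\lambda',r')$.
\end{proof}

\begin{remark}
We estimate $\norm{(T-\lambda)^kf}$ on an exponential scale only. No non-quasianalytic bound on $\norm{T^nf}$ is used or obtained, which is why the obstruction found in \cite{CGMU} does not interfere.
\end{remark}

\section{An alternative proof of the existence of invariant subspaces in $L^2$}\label{sec_alt}

For $p=2$, and without hyperinvariance, Theorem \ref{thm_corner} and Lemma \ref{lem_smooth} can be replaced by the following theorem of Haagerup and Schultz \cite{HS}. If $S$ belongs to a II$_1$ factor and $\nu_S$ is not a point mass, then the factor contains a projection $P\ne0,1$ with $SP=PSP$. The link to the space $\mathcal{H}$ is provided by the next lemma.

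\begin{lemma}\label{lem_fiber}
If $a\in\cM$ is non-zero, then $a(t)\ne0$ for a.e.\ $t\in\TT$.
\end{lemma}

\begin{proof}
Multiplication by the indicator function of $\{t:a(t)=0\}$ is a projection $z$ in the commutant of $\cM$, and $az=0$. The product of a non-zero element of a factor with a non-zero element of its commutant is non-zero. So $z=0$.
\end{proof}

By Corollary \ref{coro_two}, the Haagerup--Schultz theorem applies to $T=AU$ when $I(A)>-\infty$. Lemma \ref{lem_fiber}, applied to $P$ and to $1-P$, shows that $P(t)$ is a non-trivial projection on $\mathcal{H}$ for a.e.\ $t$. For a.e.\ $t$ its range is invariant under $T(t)=e(t)\pi(T)$, and therefore under $\pi(T)$.

\section{Implications for general difference operators}\label{sec_concl}

Corollary \ref{coro_two} is not restricted to a single shift. For a general difference operator, changing the phase no longer amounts to a rotation, and we obtain a statement for almost every phase.

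\begin{theorem}\label{thm_diff}
Let $A_m,\dots,A_n\in L^\infty(\Omega,M_d(\CC))$, with $n\ge1$ and $I(A_n)>-\infty$. For a.e.\ $t\in\TT$, the operator
\[
(D(t)f)(x)=\sum_{k=m}^ne(kt)A_k(x)f(\tau^kx)
\]
has a non-trivial closed hyperinvariant subspace in $L^2(\Omega,\CC^d)$.
\end{theorem}

\begin{proof}
Take non-regular points $\lambda\neq\lambda'$ of $D$, and let $r:=\abs{\lambda-\lambda'}/3$. Theorem \ref{thm_corner} and (M1) give non-zero $a,b\in\cM$ such that, for a.e.\ $t$ and all $k\ge0$,
\[
\norm{(D(t)-\lambda)^ka(t)}\le r^k,\qquad\norm{b(t)(D(t)-\lambda')^k}\le r^k .
\]
By Lemma \ref{lem_fiber}, $a(t)$ and $b(t)$ are non-zero for a.e.\ $t$. The space $\cV(\lambda,r)$ associated with $D(t)$ contains the range of $a(t)$. By Lemma \ref{lem_sep}, it lies in the kernel of $b(t)$.
\end{proof}

We close with two limitations of the method.

\begin{enumerate}
\item For operators with more than one term, we do not know whether Theorem \ref{thm_diff} holds for every $t$.
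\item If $d=1$ and $I(A)=-\infty$, the proof of Proposition \ref{prop_exact} gives $u_T(\lambda)=\log\abs{\lambda}$. The origin is then the only non-regular point, and our argument yields nothing.
\end{enumerate}

\appendix

\section{Proofs of Lemmas \ref{lem_faithful} and \ref{lem_sep}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem_faithful}]
There are a unit vector $v\in\CC^d$, a number $\delta>0$ and a set $E_0$ of positive measure on which $\abs{c_0(x)v}\ge\delta$. Choose $N$ with $\sum_{\abs{n}>N}\norm{c_n}_\infty<\delta$.

An ergodic transformation of a non-atomic space is aperiodic. So $E_0$ contains a set $E$ of positive measure with $E\cap\tau^nE=\emptyset$ for $0<\abs{n}\le N$. For $f=\mathbf{1}_Ev$ and a.e.\ $x\in E$,
\[
\abs{(\pi(c)f)(x)}\ge\delta-\sum_{\abs{n}>N}\norm{c_n}_\infty>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_sep}]
Let $f\in\cE(\lambda,r)$, and choose $\delta>0$ with $r+s+2\delta<\abs{\lambda-\zeta}$. There is $C$ such that, for all $j\geq0$,
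\[
\norm{(T-\lambda)^jf}\le C(r+\delta)^j,\qquad\norm{R(T-\zeta)^j}\le C(s+\delta)^j .
\]
Since $\lambda-\zeta=(T-\zeta)-(T-\lambda)$,
\[
(\lambda-\zeta)^kRf=\sum_{j=0}^k\binom kj(-1)^jR(T-\zeta)^{k-j}(T-\lambda)^jf .
\]
Hence $\abs{\lambda-\zeta}^k\norm{Rf}\le C^2(r+s+2\delta)^k$ for all $k$, which forces $Rf=0$. By continuity, $R$ vanishes on the closure of $\cE(\lambda,r)$.
\end{proof}

\end{document}
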